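\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spe}{sp}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{sorite}[thm]{Sorites}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title[Abhyankar's lemma for analytic coverings]{The perfectoid Abhyankar lemma for analytic coverings}
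\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Andr\'e's perfectoid Abhyankar lemma to all finite \'etale coverings of the analytic complement of a Zariski closed set, with no condition along the boundary. In finite dimension, the power-bounded functions on such a covering form an almost finite \'etale algebra, without reduction modulo $p^m$. The covering is therefore algebraic: this is a perfectoid Riemann existence theorem, valid in every characteristic. In infinite dimension we determine exactly when these conclusions hold. The method also applies to open polydiscs and to $p$-adic local systems.

\medskip\noindent
{\sc R\'esum\'e.} En dimension finie, tout rev\^etement \'etale fini analytique d'un ouvert de Zariski d'un affino\"{\i}de perfecto\"{\i}de, de degr\'e constant, poss\`ede un mod\`ele entier presque \'etale fini, et il est donc alg\'ebrique. En dimension infinie, on donne un crit\`ere exact et des contre-exemples.
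\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

\subsection{}
Let $K$ be a perfectoid field of residue characteristic $p$, and let $A$ be a perfectoid $K$-algebra. By the almost purity theorem of Faltings, Scholze \cite{S1} and Kedlaya--Liu \cite{KL}, the power-bounded elements of a finite \'etale $A$-algebra form an almost finite \'etale $A^\circ$-algebra.

Y. Andr\'e's perfectoid Abhyankar lemma \cite[th.~0.3.1]{A} allows ramification along a non-zero-divisor $g\in A^\circ$ having compatible $p$-power roots. It starts from a finite \'etale extension of $A[1/g]$, and concerns the integral closure $B^\circ$ of $g^{-1/p^\infty}A^\circ$ in that extension. The ring $B^\circ$ is almost perfectoid, its trace is almost surjective, and $B^\circ/p^m$ is almost finite \'etale over $A^\circ/p^m$ for every $m$. Here ``almost'' refers to the ideal generated by $K^{\circ\circ}g^{1/p^\infty}$.

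\subsection{}
This lemma was refined by Gabber and Ramero \cite[\S16.9]{GR2}, and a version for non-complete rings was given by Nakazato and Shimomoto \cite{NS}. Bhatt and Scholze \cite[th.~10.9]{BS} extended it to any perfectoid ring and any finitely generated ideal. Their theorem retains two features of the original: the covering is given on a \emph{scheme}, and almost finiteness is obtained \emph{modulo $p^m$}.

The first feature is a condition of meromorphy along the branch locus. For normal rigid spaces of characteristic $0$ it is automatic, by the Riemann existence theorem of Gabber and L\"utkebohmert \cite{L}, \cite{Ha}. In characteristic $p$ it is not: the covering
\begin{equation}\label{AS}
y^p-y=\sum_{n\ge1}\varpi^{n^2}T^{-n}\qquad(0<|\varpi|<1)
\end{equation}
of the punctured disc has an essential singularity. By tilting, such equations also define coverings of the perfectoid punctured disc in characteristic $0$.

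\subsection{}\label{setup}
Our purpose is to remove the hypothesis of meromorphy, and to recover it as a conclusion. Let $X=\Spa(A,A^+)$ be affinoid perfectoid over $K$. Let $J$ be any ideal of $A$, with zero locus $Z\subset X$, and put
\[
U=X\setminus Z,\qquad \sU=\Spec A\setminus\Spec(A/J),\qquad
\m=\{f\in A^{\circ\circ}: f|_Z=0\}.
\]
The ideal $\m$ of $A^\circ$ is idempotent (cor.~\ref{transfer}), and we use the basic setup $(A^\circ,\m)$. In Andr\'e's situation $J=(g)$, and $\m$ contains his ideal.

By a \emph{covering} we mean a finite \'etale morphism of constant degree $r\geq1$. For a covering $\pi:V\to U$ of adic spaces, we put
\[
R=\sO^\circ(U),\qquad S=\sO^\circ(V),
\]
where $\sO^\circ$ is the sheaf of functions bounded by $1$. The covering is \emph{algebraic} if it is the analytification of a covering of $\sU$. For the coverings considered by Andr\'e, $S$ is the ring $B^\circ$ above \cite[\S5.3]{A}. We fix a pseudo-uniformizer $\varpi$ with compatible $p$-power roots and $|p|\le|\varpi|$.

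\begin{thm}\label{T1}
Assume that $U$ has finite Krull dimension $d$. Let $V\to U$ be any covering of degree $r$.
\begin{enumerate}
\item $S$ is almost finite \'etale over $A^\circ$. For every $f\in\m$, multiplication by $f$ on $S$ factors through $(A^\circ)^{4(d+1)r}$.
\item Frobenius on $S/\varpi$ and the trace $S\to R$ are almost surjective.
\item $V$ is algebraic. Analytification is an equivalence between the coverings of $\sU$ and those of $U$.
\end{enumerate}
\end{thm}

The dimension is finite when $X$ is pro-\'etale over a rigid space, or when $A^+$ has a dense subring integral over a noetherian ring of finite dimension. Indeed, the ranks of the valuations are then bounded. No hypothesis is made on the characteristic, on $J$, or on the existence of roots.

The singularity of \eqref{AS} must therefore disappear on the perfectoid disc. In this example one can see it directly: replacing the $n$-th term by its $q_n$-th root, where $q_n$ is the power of $p$ in $[n,pn)$, leaves the covering unchanged and gives an element of $T^{-1}K\langle T^{1/p^\infty}\rangle$.

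\subsection{}
One would like to drop the hypothesis on the dimension. The next theorem shows that this is impossible, and describes exactly what remains true.

\begin{thm}\label{T2}
Let $U$ have arbitrary dimension, and let $\pi:V\to U$ be a covering.
\begin{enumerate}
\item Assertion $(2)$ of th.~\ref{T1} holds, and $S/\varpi^k$ is almost finite \'etale over $A^\circ/\varpi^k$ for every $k$.
\item If $J$ is finitely generated, the following conditions are equivalent:
\begin{enumerate}
\item $S$ is almost finite \'etale over $A^\circ$;
\item $S$ is an almost finitely generated $A^\circ$-module;
\item $V$ is algebraic;
\item the number of generators of the $\sO(W)$-module $\sO(\pi^{-1}W)$ is bounded, as $W$ runs through the affinoid perfectoid opens of $U$.
\end{enumerate}
\item Let $G$ be a finite group. If $G$ is a $p$-group, these conditions hold for every $G$-torsor. Otherwise they fail for some $G$-torsor, with $K$ of either characteristic and $J$ generated by a non-zero-divisor having compatible $p$-power roots.
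\end{enumerate}
\end{thm}

Point $(1)$ says that Andr\'e's three conclusions hold for all analytic coverings; its proof is close to \cite[\S4.4]{A}. The implication $(c)\Rightarrow(a)$ contains an answer to the question raised in \cite[\S0.3, \S5.2]{A}; in characteristic $p$, compare \cite[th.~3.5.28]{GR1}. Points $(1)$ and $(3)$ together show that almost finiteness cannot be deduced formally from almost finiteness modulo every $\varpi^k$.

\subsection{}
The method gives two further extensions. First, \emph{almost purity holds for the bounded functions on a perfectoid open polydisc, and every covering of the polydisc is defined over the ring of bounded functions} (th.~\ref{Ttube}). Second, the monodromy may be infinite: \emph{in finite dimension, the sections of norm $\le1$ of the bundle attached to a $\Z_p$-local system on $U$ form an almost finite projective $A^\circ$-module} (th.~\ref{Tloc}).

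\subsection{}
We exhaust the space by affinoids. On each of them $\pi_*\sO_V$ is a direct summand of some $\sO^N$, through maps of norm arbitrarily close to $1$. In \S\ref{width} we bound $N$ independently of the affinoid. In \S\ref{glue} we assemble these splittings into a global one of size $2N$ and of arbitrarily slow growth. Two successive splittings differ by three unipotent matrices, whose entries can be approximated by global functions of slow growth (\S\ref{approx}).

Several ideas are borrowed. The truncation of series in \S\ref{approx} comes from the perfectoid Riemann extension theorem of Scholze \cite[\S II.3]{S2}, as developed in \cite[\S4]{A} and \cite[\S4]{B}. The gluing combines Whitehead's lemma with the exhaustion argument of Cartan and Grauert for Stein spaces. The induction on boundaries in \S\ref{FS} adapts Heitmann's non-noetherian Forster--Swan theorem \cite{He}. The use of Frobenius in \S\ref{frob} is that of \cite[th.~3.5.28]{GR1}. The counterexample is modelled on the algebraic proofs of the Borsuk--Ulam theorem, cf.~\cite{AP}.

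\section{Preliminaries.}

\subsection{Perfectoid spaces.}
All spaces are perfectoid over $K$ or $K^\flat$, and ``affinoid'' means affinoid perfectoid. We write $\sO^\flat$ for the structure sheaf of the tilt, and regard $\varpi$ as an element of $K^\flat$. If $h$ is a section of $\sO^\flat$, then $h^s$ stands for $(h^s)^\sharp$ whenever it is used as a section of $\sO$. Exponents of functions, in particular $\eps$ and $\delta$, lie in $\Z[1/p]$. The locus where a function $h$ on $U$ is non-zero is denoted by $U[1/h]$.

Except in \S\ref{FS}, estimates are understood at the points of rank one, with the absolute value extending that of $K$. On an affinoid, the resulting supremum norm is complete and defines the topology. Every maximal ideal of $\sO(W)$ is the support of a point of the affinoid $W$, so generation of a finite $\sO(W)$-module can be tested on fibres.

We use the following facts about an affinoid $W$.
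\begin{itemize}
\item[(P1)] \cite[th.~6.3]{S1} Rational subsets of $W$ are affinoid and compatible with tilting. The group $H^1(W,\sO^\circ)$ is killed by $K^{\circ\circ}$.
\item[(P2)] \cite[lem.~6.4]{S1} Let $f_1,\dots,f_k,h\in\sO^{\flat\circ}(W)$, where $h$ is invertible on $W$ or $f_1$ is a power of $\varpi$. Put $y_i=f_i/h$. Every topologically nilpotent function on $\{|f_i|\le|h| \text{ for all } i\}$ is a sum $\sum_{\nu\in\N[1/p]^k}c_\nu y^\nu$, with $c_\nu\in\sO^\circ(W)$ tending to $0$.
\item[(P3)] \cite[cor.~6.7]{S1} For $f\in\sO(W)$ and $k\geq0$, there is $h\in\sO^\flat(W)$ with $|f-h^\sharp|\le|\varpi|^{1/2}\max(|f|,|\varpi|^k)$.
\item[(P4)] \cite[th.~7.9, 7.12]{S1} Coverings $V\to W$ are affinoid, correspond to finite \'etale $\sO(W)$-algebras, and are preserved by the tilting equivalence. The algebra $\sO^\circ(V)$ is almost finite \'etale over $\sO^\circ(W)$ with respect to $K^{\circ\circ}$. In particular the image of its trace contains $K^{\circ\circ}$ \cite[\S1.8]{A}.
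\item[(P5)] \cite[th.~7.4, rem.~7.5]{BS} The zero locus $Z$ of an ideal of $\sO(W)$ is affinoid perfectoid, and the cokernel of $\sO^{\flat\circ}(W)\to\sO^{\flat\circ}(Z)$ is killed by $K^{\circ\circ}$.
\end{itemize}

\subsection{Almost finite \'etale algebras.}\label{almost}
Let $R$ be a ring with an idempotent ideal $\m$. A module $M$ is \emph{almost finitely generated} if, for each $f\in\m$, the submodule $fM$ lies in a finitely generated one. It is \emph{almost finite projective} if each $f\cdot\mathrm{id}_M$ factors through a finite free module. An algebra $S$, with multiplication $\mu:S\otimes_RS\to S$, is \emph{almost finite \'etale} if it is almost finite projective and each $f\in\m$ is the image under $\mu$ of an element killed by $\ker\mu$. Each of these conditions can be checked on generators of $\m$.

\begin{sorite}\label{sor}
Let $\tau:S\to R$ be linear. Let $f\in R$ and $b_i,b_i'\in S$ $(1\le i\le N)$ satisfy
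\begin{equation}\label{dual}
\sum b_ib_i'=f,\qquad \sum\tau(zb_i)\,b_i'=fz\quad(z\in S).
\end{equation}
Then $f\cdot\mathrm{id}_S$ factors through $R^N$. The element $f\sum b_i\otimes b_i'$ is killed by $\ker\mu$ and has image $f^2$. In particular $S[1/f]$ is finite \'etale over $R[1/f]$.
\end{sorite}

\begin{proof}
Define $\Phi:S\otimes_RS\to\mathrm{End}_R(S)$ by $\Phi(x\otimes y)(z)=\tau(zx)y$. Every tensor $w$ satisfies $fw=\sum b_i'\otimes\Phi(w)(b_i)$, so $f$ kills $\ker\Phi$. For $x\in S$, both $\sum xb_i\otimes b_i'$ and $\sum b_i\otimes xb_i'$ are sent by $\Phi$ to multiplication by $fx$. This proves the assertion on $\ker\mu$, and the rest is immediate.
\end{proof}

For a covering $V\to U$, let $e$ be the characteristic function of the diagonal of $V\times_UV$. Take $R=\sO^\circ(U)$, $S=\sO^\circ(V)$ and $\tau=\Tr$. Then \eqref{dual} follows from the equality of functions
\begin{equation}\label{diag}
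fe=\sum_{i=1}^N b_i\otimes b_i'\quad\text{on }V\times_UV,\qquad b_i,b_i'\in S.
\end{equation}
If \eqref{diag} holds up to an error bounded by $|\varpi|^k$, then \eqref{dual} holds modulo $\varpi^k$.

\section{Approximation (and extension) of bounded functions.}\label{approx}

\subsection{Tubes.}
\begin{defn}
A \emph{tube} $(U,t)$ is a perfectoid space $U$ with functions $t,a_1,\dots,a_k\in\sO^\flat(U)$ such that $0<|t|<1$, $|a_i|<1$, and the open sets
\[
U_n=\{|a_1|^n\le|t|,\dots,|a_k|^n\le|t|\}\qquad(n\geq1)
\]
are affinoid. These sets increase, and their union is $U$.
\end{defn}

\begin{exs}\label{extube}
Let $X=\Spa(A,A^+)$ be affinoid.

$(1)$ For $h\in A^{\flat\circ\circ}$, the pair $(X[1/h],h)$ is a tube, with $a_1=\varpi$.

$(2)$ For $a_1,\dots,a_k\in A^{\flat\circ}$, the locus where the $a_i$ are topologically nilpotent is a tube, with $t=\varpi$. The perfectoid open unit polydisc is of this form.

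$(3)$ A covering of a tube is a tube.
\end{exs}

\begin{prop}\label{runge}
Let $(U,t)$ be a tube and $\eps>0$. For every $f\in\sO^\circ(U_m)$ there is $\tilde f\in\sO(U)$ such that
\[
|\tilde f|\le|t|^{-\eps}\ \text{ on }U,\qquad
|\tilde f-f|\le|t|^{\frac{\eps m}{p^2n}-\eps}\ \text{ on }U_n\ \text{ for all }n\le m.
\]
Moreover $t^\eps$ kills $H^1(U,\sO^\circ)$.
\end{prop}

\begin{proof}
Let $m'\geq m$ and $\delta>0$. Inside $U_{m'}$, the set $U_m$ is defined by $|y_i|\le1$, where $y_i=a_i^m/t$. By (P2) we can write $t^\delta f=\sum c_\nu y^\nu$ with $c_\nu\in\sO^\circ(U_{m'})$. Put
\[
f'=t^{-\delta}\sum_{\nu_1+\dots+\nu_k\le\delta}c_\nu y^\nu .
\]
We have $|y_i|\le|t|^{-1}$ on $U_{m'}$, and $|y_i|\le|t|^{m/n-1}$ on $U_n$. So $f'$ converges on $U_{m'}$, and
\begin{equation}\label{step}
|f'|\le|t|^{-2\delta}\ \text{ on }U_{m'},\qquad |f'-f|\le|t|^{\delta m/n-2\delta}\ \text{ on }U_n\quad(n\le m).
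\end{equation}

Now take $m_j=p^{2j}m$ and $\delta_j=\eps/p^{j+2}$, and put $\eta_j=2\sum_{i<j}\delta_i\le\eps$. Start from $f_0=f$ and apply \eqref{step} successively to $t^{\eta_j}f_j$. We obtain $f_j\in\sO(U_{m_j})$ with $|f_j|\le|t|^{-\eta_j}$ and
\[
|f_{j+1}-f_j|\le|t|^{p^j\frac{\eps m}{p^2n}-\eps}\ \text{ on }U_n\quad(n\le m_j).
\]
The $f_j$ converge on every $U_n$, and their limit is the required $\tilde f$.

Next let $(f_m)\in\prod_m\sO^\circ(U_m)$, and put
\[
z_m=\sum_{j\geq m}(f_j-\tilde f_j)-\sum_{j<m}\tilde f_j\ \in\sO(U_m).
\]
The series converges, $|z_m|\le|t|^{-\eps}$, and $z_m-z_{m+1}=f_m$. Thus $t^\eps$ kills $\lim^1\sO^\circ(U_m)$. By (P1) it also kills $\lim H^1(U_m,\sO^\circ)$. So $t^{2\eps}$ kills $H^1(U,\sO^\circ)$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Extension by zero.}
The first assertion below is a form of the perfectoid Riemann extension theorem. We include its short proof.

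\begin{lemma}\label{zero}
Let $U$ be a perfectoid space, let $h\in\sO^\flat(U)$ satisfy $|h|<1$, and let $\eps>0$.
\begin{enumerate}
\item For $u\in\sO^\circ(U[1/h])$, the function $h^\eps u$ extends uniquely to an element of $\sO^\circ(U)$ vanishing outside $U[1/h]$.
\item If $(U[1/h],h)$ is a tube, then $h^\eps$ kills $H^1(U,\sO^\circ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ Uniqueness is clear, so we may assume $U$ affinoid. Choose $\delta>0$ with $3\delta\le\eps$. On $W_m=\{|\varpi|^m\le|h|\}$, write $h^\delta u=\sum c_\nu(\varpi^m/h)^\nu$ by (P2), and put
\[
u_m=\sum_{\nu\le\delta}c_\nu\varpi^{m\nu}h^{2\delta-\nu}\in h^\delta\sO^\circ(U).
\]
On $W_m$ we have $|u_m-h^{3\delta}u|\le|\varpi|^{m\delta}$. Outside $W_m$, both $u_m$ and $h^{3\delta}u$ are bounded by $|h|^\delta\le|\varpi|^{m\delta}$. So $u_m$ converges uniformly to the extension of $h^{3\delta}u$ by zero.

$(2)$ Let $j$ be the inclusion of $U[1/h]$. By $(1)$, multiplication by $h^\eps$ on $\sO^\circ$ factors through $j_*\sO^\circ$. The group $H^1(U,j_*\sO^\circ)$ embeds in $H^1(U[1/h],\sO^\circ)$, which is killed by $h^\eps$. So $h^{2\eps}$ kills $H^1(U,\sO^\circ)$ for every $\eps$.
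\end{proof}

\subsection{The ideal $\m$.}
We return to the notation of \S\ref{setup}, and put $\m^\flat=\{h\in A^{\flat\circ\circ}:h|_Z=0\}$. Perfectoid ideals are known to be topologically generated by elements with compatible roots (see \cite{N}). We need generation in the algebraic sense.

\begin{prop}\label{two}
Every $f\in\m$ lies in $h_0^\sharp A^\circ+h_1^\sharp A^\circ$ for some $h_0,h_1\in\m^\flat$.
\end{prop}

\begin{proof}
Enlarging $Z$, we may assume $U=X[1/f]$. Replacing $\varpi$ by a root, we may assume $|f|\le|\varpi|$.

$a)$ \emph{For every quasi-compact $W\subset U$ there is $h\in\m^\flat$ with $|h|\geq|\varpi|$ on $W$.} Choose $n$ with $|f|\geq|\varpi|^n$ on $W$. By (P3) there is $h'\in A^{\flat\circ\circ}$ with $|h'|=|f|$ on $W$ and $\sup_Z|h'|<|\varpi|^{n+1}$. By (P5), $h'$ agrees on $Z$ with an element $h''$ of $\varpi^{n+1}A^{\flat\circ}$. The difference $h'-h''$ lies in $\m^\flat$ and has no zero on $W$. A high $p$-power root of it will do.

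$b)$ Choose inductively $v_0,v_1,\ldots\in\m^\flat$ with $|v_n|\geq|\varpi|$ on the quasi-compact set
\[
W_n=\{|f|\geq|\varpi|^{n+2}\}\cup\bigcup_{i<n}\{|v_i|\geq|\varpi|^{n+2}\}\subset U.
\]
For $c=0,1$, form in $A^\flat$ the sum $h_c=\sum_{n\equiv c\ (2)}\varpi^nv_n\in\m^\flat$.

Let $x\in U$, let $n$ be minimal with $x\in W_n$, and take $c\equiv n$. At $x$, the $n$-th term of $h_c$ has absolute value $\geq|\varpi|^{n+1}$. The later terms have absolute value $\le|\varpi|^{n+2}$. The earlier ones have absolute value $<|\varpi|^{n+1}$, because $x\notin W_{n-1}$. Hence $|h_c(x)|\geq|\varpi|^{n+1}\geq|f(x)|$. After replacing the $h_c$ by their $p^2$-th roots, we have
\[
|f|\le\max(|h_0|,|h_1|)^3 .
\]

$c)$ Cover $U$ by its open subsets $U^0=\{|h_1|\le|h_0|\}$ and $U^1=\{|h_0|\le|h_1|\}$. On their intersection $f/(h_0^2h_1)$ is bounded by $1$. By lemma~\ref{zero}, $h_0$ kills $H^1(U,\sO^\circ)$. The Mayer--Vietoris sequence therefore gives
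\[
f/(h_0h_1)=\phi_0-\phi_1,\qquad\phi_c\in\sO^\circ(U^c).
\]
The pair $(f/h_0-h_1\phi_0,\ h_0\phi_0)$ on $U^0$ and the pair $(-h_1\phi_1,\ f/h_1+h_0\phi_1)$ on $U^1$ agree on the intersection. They define $(u_0,u_1)\in R^2$ with $f=u_0h_0+u_1h_1$. By lemma~\ref{zero}, $u_ch_c^{1-1/p}$ extends by zero to an element of $A^\circ$. Thus $f\in h_0^{1/p}A^\circ+h_1^{1/p}A^\circ$.
\end{proof}

\begin{cor}\label{transfer}
The ideal $\m$ is idempotent, and it kills the kernel and cokernel of $A^\circ\to R$. Suppose that an $R$-algebra $S$ admits identities \eqref{dual} with $f=h^\sharp$ for every $h\in\m^\flat$. Then $S$ is almost finite \'etale over $A^\circ$. If these identities have at most $N$ terms, multiplication by any element of $\m$ factors through $(A^\circ)^{2N}$. The assertions about $S$ also hold with $A^\circ$ and $R$ replaced by their reductions modulo $\varpi^k$.
\end{cor}

\begin{proof}
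The $h^\sharp$ generate $\m$, and $\m^\flat$ is stable under $p$-th roots; so $\m=\m^2$. Extending $h^\eps u$ by zero defines an $A^\circ$-linear map $R\to A^\circ$, whose two composites with $A^\circ\to R$ are multiplication by $h^\eps$. This proves the first sentence. It also turns a factorization of $h^{1/p}$ through $R^N$ into a factorization of $h^\sharp$ through $(A^\circ)^N$. Finally, the kernel of the surjection $S\otimes_{A^\circ}S\to S\otimes_RS$ is generated by the $u\otimes1-1\otimes u$ with $u\in R$, so it is killed by $\m$. We conclude by \ref{sor} and \ref{two}. Each step remains valid modulo $\varpi^k$.
\end{proof}

\section{Gluing with slow growth.}\label{glue}

\subsection{Frames.}
A \emph{normed bundle} is a vector bundle $\sE$ with an ultrametric norm on the fibre $\sE\otimes\sH(x)$ at each point $x$ of rank one. We give $\sO^N$ the maximum norm. For a morphism of normed bundles, $\|\cdot\|$ denotes the operator norm on fibres, as a function of $x$.

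\begin{defn}
Let $t$ be a section of $\sO^\flat$ with $0<|t|<1$. An \emph{$\eps$-frame of size $N$} of $\sE$, relative to $t$, is a pair of morphisms
\[
\sE\xrightarrow{\ \alpha\ }\sO^N\xrightarrow{\ \beta\ }\sE,\qquad
\beta\alpha=1,\qquad\|\alpha\|,\|\beta\|\le|t|^{-\eps}.
\]
We say that $\sE$ has \emph{width $\le N$} if, on every affinoid open and for every $\eps>0$, it has an $\eps$-frame of size $N$.
\end{defn}

The width does not depend on $t$, since on an affinoid $|t|$ lies between two positive powers of $|\varpi|$. No compatibility is required between the frames on different affinoids.

\subsection{From affinoids to tubes.}
\begin{thm}\label{oka}
Let $\sE$ be a normed bundle of width $\le N$ on a tube $(U,t)$. For every $\eps>0$, it has an $\eps$-frame of size $2N$ on the whole of $U$.
\end{thm}

\begin{proof}
Choose $\eps_0>0$ with $19\eps_0\le\eps$, and put $\eps_j=\eps_0/p^j$. By prop.~\ref{runge} there are integers $n_0<n_1<\cdots$ such that the affinoids $W_j=U_{n_j}$ have the following property.

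\smallskip\noindent$(*)$ \emph{Every function on $W_{j+1}$ bounded by $|t|^{-2\eps_j}$ is approximated on $W_j$, within $|t|^j$, by a function on $U$ bounded by $|t|^{-3\eps_j}$.}\smallskip

Choose an $\eps_j$-frame of size $N$ on $W_{j+1}$. Regard it as a frame $(\alpha_j,\beta_j)$ through $\sO^N\oplus\sO^N$, using only the first summand if $j$ is even and only the second if $j$ is odd. Then $\beta_j\alpha_{j+1}=\beta_{j+1}\alpha_j=0$. On $W_{j+1}$, put
\[
P_j=\alpha_j\beta_{j+1},\qquad Q_j=\alpha_{j+1}\beta_j,\qquad g_j=(1-Q_j)(1+P_j)(1-Q_j).
\]
Each of the matrices $P_j,Q_j$ is concentrated in one off-diagonal block, and is bounded by $|t|^{-2\eps_j}$. Applied from right to left, the three factors of $g_j$ send $\alpha_{j+1}$ successively to $\alpha_{j+1}$, $\alpha_{j+1}+\alpha_j$ and $\alpha_j$. A similar computation applies to $\beta_j$, and we get
\begin{equation}\label{white}
g_j\alpha_{j+1}=\alpha_j,\qquad\beta_jg_j=\beta_{j+1}.
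\end{equation}

Apply $(*)$ to the entries of these two blocks. This gives matrices $\tilde P_j,\tilde Q_j$ on $U$ of the same block shape, hence of square zero. So $\tilde g_j=(1-\tilde Q_j)(1+\tilde P_j)(1-\tilde Q_j)$ is invertible on all of $U$, and
\[
\|\tilde g_j^{\pm1}\|\le|t|^{-9\eps_j}\ \text{ on }U,\qquad
\|\tilde g_j^{\pm1}-g_j^{\pm1}\|\le|t|^{j-6\eps_j}\ \text{ on }W_j.
\]
Put $G_j=\tilde g_0\cdots\tilde g_{j-1}$. Since $\sum\eps_j\le2\eps_0$, we have $\|G_j^{\pm1}\|\le|t|^{-18\eps_0}$. Hence $\alpha_j'=G_j\alpha_j$ and $\beta_j'=\beta_jG_j^{-1}$ form an $\eps$-frame on $W_{j+1}$. By \eqref{white},
\[
\alpha'_{j+1}-\alpha'_j=G_j(\tilde g_j-g_j)\alpha_{j+1},\qquad
\beta'_{j+1}-\beta'_j=\beta_{j+1}(\tilde g_j^{-1}-g_j^{-1})G_j^{-1}.
\]
Both differences are bounded by $|t|^{j-25\eps_0}$ on $W_j$.

On a fixed $W_i$, the matrices of functions $\alpha_j'\beta_i$ and $\alpha_i\beta_j'$ therefore converge uniformly. So $\alpha_j'=(\alpha_j'\beta_i)\alpha_i$ and $\beta_j'=\beta_i(\alpha_i\beta_j')$ converge to morphisms of bundles. These limits are compatible as $i$ varies, and form an $\eps$-frame on $U$.
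\end{proof}

\section{The width of a covering.}\label{width}

In this section $W=\Spa(D,D^+)$ is an affinoid.

\subsection{Generators (and dimension).}\label{FS}
The ring $D$ is not noetherian in general, and our hypothesis bears on $W$ and not on $\Spec D$. We therefore argue on the special fibre of a blow-up.

\begin{prop}\label{forster}
If $\dim W\le d$, every finite projective $D$-module $P$ of rank $r$ is generated by $(d+1)r$ elements.
\end{prop}

\begin{proof}
Here we use points of all ranks. Choose finite generating sets of $P$ and of its dual. Let $(\lambda_i,s_i)$ run through all pairs consisting of an $r$-tuple of generators of the dual and an $r$-tuple of generators of $P$. The functions $f_i=\det\langle\lambda_i,s_i\rangle$ have no common zero. Put $M(x)=\max_i|f_i(x)|$.

At a point $x$, the generators span free $k(x)^+$-lattices $L_x$ and $L_x'$ in the fibres of $P$ and of its dual. Bases of these lattices can be extracted from the generators. Consequently, for $r$-tuples $s$ in $L_x$ and $\lambda$ in $L'_x$,
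\begin{equation}\label{lattice}
|\det\langle\lambda,s\rangle|\le M(x),\ \text{ with equality if and only if both are bases.}
\end{equation}

$a)$ Let $\Gamma_n=\{u\in D:|u|\le M^n\text{ on }W\}$ and $\Gamma=\bigoplus_{n\geq0}\Gamma_n$. For $x\in W$, the elements $u\in\Gamma_n$ with $|u(x)|<M(x)^n$ are the homogeneous elements of a prime ideal $\spe(x)$. Let $O_i\subset\Proj\Gamma$ be the affine open defined by $f_i\in\Gamma_1$. We claim that \emph{$Y=\spe(W)$ is closed in $\bigcup O_i$, of dimension $\le d$.}

The preimage of a standard open is a rational subset. So $\spe$ is a spectral map and $Y$ is pro-constructible. It suffices to show that specializations lift: then $Y$ is closed, and its chains lift to $W$.

Let $y\in O_i$ be a specialization of $\spe(x)$. The ring $\sO(O_i)$ maps to $k(x)^+$, and $\spe(x)$ is the preimage of the maximal ideal. In the residue field of $k(x)^+$, choose a valuation ring containing the image of $\sO(O_i)$ and centred at $y$. Its preimage in $k(x)^+$ is an open and bounded valuation ring containing the image of $D^+=\Gamma_0$. It defines a specialization $x'\in W$ of $x$ with $\spe(x')=y$.

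$b)$ Call a determinant \emph{admissible} if it has the form
\[
\Delta=\det\Big\langle\sum u_i\lambda_i,\ \sum u_is_i\Big\rangle,\qquad u_i\in\Gamma_n\ \text{ for some }n.
\]
By \eqref{lattice}, $\Delta\in\Gamma_{2rn+1}$. We show by induction on $k\geq-1$ that \emph{for every closed $Y'\subset Y$ of dimension $\le k$, there are $k+1$ admissible determinants with no common zero on $Y'$.} For $k=-1$ the set $Y'$ is empty.

Let $\partial_i$ be the boundary of $Y'\cap O_i$ in $Y'$. Since $Y'\cap O_i$ is a quasi-compact open, every point of $\partial_i$ is a proper specialization of one of its points. So $\bigcup\partial_i$ has dimension $\le k-1$. Choose $k$ admissible determinants with no common zero on $\bigcup\partial_i$, and let $Y''$ be their common zero locus in $Y'$.

Each $Y''\cap O_i$ is open and closed in $Y''$. So $Y''$ is a disjoint union of open and closed subsets $Y_i\subset O_i$. On the affine scheme $O_i$ there is a function $v/f_i^m$ that is non-zero on $Y_i$ and zero on the rest of $Y''\cap O_i$. Then $u_i=vf_i$ is non-zero on $Y_i$ and zero on the rest of $Y''$. Taking powers, we give all the $u_i$ the same degree $n$.

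Suppose $\spe(x)\in Y_i$. By \eqref{lattice}, $s_i$ is a basis of $L_x$. The tuple $\sum_j(u_j/f_i^n)s_j$ is congruent to a unit multiple of $s_i$ modulo the maximal ideal, so it is also a basis. The same holds for the $\lambda_j$. Hence the admissible determinant attached to $(u_i)$ has no zero on $Y''$. This completes the induction.

$c)$ Taking $Y'=Y$, we obtain $d+1$ tuples $\sum u_is_i$. At every point of $W$, one of them is a basis of the fibre of $P$. Together they generate $P$.
\end{proof}

\subsection{Generators (and tilting).}
\begin{lemma}\label{tilt}
Let $V\to W$ be a covering of degree $r$. If $\sO(V)$ is generated by $n$ elements as a $D$-module, the number of generators of the $D^\flat$-module $\sO^\flat(V)$ is bounded in terms of $r$ and $n$. If $V$ is a torsor under a $p$-group, it is bounded in terms of $r$ alone.
\end{lemma}

\begin{proof}
$a)$ Suppose first that $V$ is a torsor under a group $G$. Let $\gamma\in G$ have prime order $\ell$. We construct a set $\Sigma_\gamma\subset\sO^\flat(V)$ of bounded size such that, on each $\gamma$-orbit of geometric points, some member of $\Sigma_\gamma$ is non-constant.

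If $\ell=p$, Artin--Schreier theory gives a single element $c$ with $\gamma c-c=1$.

If $\ell\ne p$, let $b_1,\dots,b_n$ generate $\sO(V)$, and put $z_i=b_i-\ell^{-1}\sum_j\gamma^jb_i$. The $b_i$ span the functions on each geometric fibre, so the $z_i$ have no common zero. Choose $k$ with $\max|z_i|\geq|\varpi|^k$ on $V$. By (P3) there are $c_i\in\sO^\flat(V)$ with $|z_i-c_i^\sharp|<\max(|z_i|,|\varpi|^k)$. We take $\Sigma_\gamma=\{c_1,\dots,c_n\}$.

On a given orbit, let $\rho$ be the largest value of all the $|z_i|$, and let $i$ be an index attaining it. Then $|z_i-c_i^\sharp|<\rho$ on the orbit. If $c_i$ were constant there, $c_i^\sharp$ would take a constant value $w$ with $|w|=\rho$. Since $z_i$ has sum zero on the orbit, we would get $|\ell w|<\rho$. This is impossible, because $|\ell|=1$.

Let $\Sigma$ be the union of the $G$-translates of the $\Sigma_\gamma$. For a geometric point $y$, the $\sigma\in G$ such that $\Sigma$ does not separate $y$ from $\sigma y$ form a subgroup. It has no element of prime order, so it is trivial. Thus $\Sigma$ separates the points of each fibre. By interpolation, the monomials of degree $<r$ in $\Sigma$ span the functions on each fibre, and so generate $\sO^\flat(V)$. For a $p$-group, $n$ has played no role.

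$b)$ In general, the complement $V'$ of the diagonals in the $r$-fold fibre product of $V$ is an $\mathfrak S_r$-torsor, and $\sO(V')$ is generated by $n^r$ elements. The trace $\sO^\flat(V')\to\sO^\flat(V)$ along the first projection is surjective, and we apply $a)$ to $V'$.
\end{proof}

\subsection{From generators to frames.}\label{frob}
For a covering $\pi$, the fibre of $\pi_*\sO_V$ at $x$ is $\prod_{\pi(y)=x}\sH(y)$. We give it the maximum norm.

\begin{lemma}\label{frames}
Let $\pi:V\to W$ be a covering such that $\sO^\flat(V)$ is generated by $N$ elements. Then $\pi_*\sO_V$ has width $\le N$. Moreover the trace pairing identifies $\pi_*\sO_V$ isometrically with its dual.
\end{lemma}

\begin{proof}
On the tilt, write $e=\sum_{i=1}^Nc_i\otimes c_i'$. This equality persists when all $c_i,c_i'$ are replaced by their $p$-th roots. So, given $0<\eps<1/2$, we may assume $|c_i|,|c_i'|\le|\varpi|^{-\eps}$. The map $\sharp$ is additive modulo $\varpi$ on power-bounded functions, whence
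\[
\Big|e-\sum c_i^\sharp\otimes c_i'^\sharp\Big|\le|\varpi|^{1-2\eps}<1 .
\]
Put $\alpha(z)=(\Tr(zc_i^\sharp))_i$ and $\beta((u_i))=\sum u_ic_i'^\sharp$. Then $\theta=\beta\alpha$ satisfies $\|\theta-1\|<1$, so it is an isometric automorphism. Thus $(\alpha,\theta^{-1}\beta)$ is an $\eps$-frame relative to $\varpi$.

In each fibre $\|\Tr(z\,\cdot)\|\le\|z\|$. The formula $z=\theta^{-1}\beta\alpha(z)$ gives $\|z\|\le|\varpi|^{-2\eps}\|\Tr(z\,\cdot)\|$, and we let $\eps$ tend to $0$.
\end{proof}

\begin{cor}\label{finw}
Let $\pi:V\to U$ be a covering of degree $r$ of any perfectoid space. If $\dim U\le d$, then $\pi_*\sO_V$ has width $\le(d+1)r$. It also has finite width if $V$ satisfies condition $(d)$ of th.~\ref{T2}, or if $V$ is a torsor under a $p$-group.
\end{cor}

\begin{proof}
On each affinoid open, apply prop.~\ref{forster} to the tilt, or apply lemma~\ref{tilt}. Then use lemma~\ref{frames}.
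\end{proof}

\section{The Abhyankar lemma and the Riemann existence theorem.}

\subsection{Almost purity on tubes.}
Let $U$ be a perfectoid space, let $R=\sO^\circ(U)$, and let $f\in R$ have no zero. The \emph{analytification} of a finite \'etale $R[1/f]$-algebra $B'$ is the space over $U$ given by $B'\otimes\sO(W)$ on each affinoid open $W$.

\begin{lemma}\label{alg}
Analytification is fully faithful, and $B'$ is recovered from its analytification $V$ as $\sO^\circ(V)[1/f]$. Every covering that satisfies \eqref{diag} is the analytification of an algebra of the same degree.
\end{lemma}

\begin{proof}
Put $S=\sO^\circ(V)$. Since $B'$ is finite projective and $R[1/f]\subset\sO(U)$, we have $B'\subset\sO(V)$. Every element of $B'$ becomes integral over $R$ after multiplication by a power of $f$, so $B'\subset S[1/f]$. Let $\sum b_i\otimes b_i'$ be the separability idempotent of $B'$. Any $z\in S$ equals $\sum\Tr(zb_i)b_i'$, with $\Tr(zb_i)\in R[1/f]$. Thus $B'=S[1/f]$, which gives full faithfulness.

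If a covering $V$ satisfies \eqref{diag}, then $S[1/f]$ is finite \'etale by \ref{sor}. For $W$ affinoid, the map $S\otimes_R\sO(W)\to\sO(\pi^{-1}W)$ has the inverse $z\mapsto\sum b_i'\otimes f^{-1}\Tr(zb_i)$. So $V$ is the analytification of $S[1/f]$. The degrees agree, since a non-zero idempotent of $R[1/f]$ is non-zero on $U$.
\end{proof}

\begin{thm}\label{Ttube}
Let $(U,t)$ be a tube, and let $\pi:V\to U$ be a covering such that $\pi_*\sO_V$ has width $\le N$. For every $s>0$ there is an identity
\begin{equation}\label{tdiag}
t^se=\sum_{i=1}^{2N}b_i\otimes b_i',\qquad b_i,b_i'\in\sO^\circ(V).
\end{equation}
In particular $\sO^\circ(V)$ is almost finite \'etale over $\sO^\circ(U)$ with respect to $(t^{1/p^\infty})$.

If $U$ has finite dimension, this applies to every covering. The coverings of $U$ are then equivalent to those of $\Spec\sO^\circ(U)[1/t]$.
\end{thm}

\begin{proof}
By th.~\ref{oka} there is an $\eps$-frame $(\alpha,\beta)$ of size $2N$ on $U$, with $2\eps\le s$. By lemma~\ref{frames} it has the form $\alpha(z)=(\Tr(zc_i))_i$, $\beta((u_i))=\sum u_ic_i'$, where $c_i,c_i'\in\sO(V)$ are bounded by $|t|^{-\eps}$. On geometric fibres, the relation $\beta\alpha=1$ reads $e=\sum c_i\otimes c_i'$. This gives \eqref{tdiag}. The other assertions follow from \ref{sor}, \ref{finw} and \ref{alg}.
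\end{proof}

For the tubes of ex.~\ref{extube} $(2)$, ``almost'' has its usual meaning relative to $K^{\circ\circ}$, and $\sO^\circ(U)[1/t]$ is the ring of bounded functions.

\subsection{Zariski open subsets.}
From now on the notation is that of \S\ref{setup}.

\begin{prop}\label{main}
Analytification is fully faithful on the coverings of $\sU$. Let $\pi:V\to U$ be a covering such that $\pi_*\sO_V$ has width $\le N$. Then $V$ is algebraic, $S$ is almost finite \'etale over $A^\circ$, and multiplication on $S$ by any $f\in\m$ factors through $(A^\circ)^{4N}$.
\end{prop}

\begin{proof}
For $h\in\m^\flat$, apply \eqref{tdiag} over the tube $X[1/h]\subset U$. Multiply the $b_i,b_i'$ by a small power of $h$ and extend them by zero to $V$ (lemma~\ref{zero}). We obtain \eqref{diag} for $f=h^\sharp$, with $2N$ terms. The assertions on $S$ follow from cor.~\ref{transfer}. By prop.~\ref{two}, an identity \eqref{diag} exists for every $f\in\m$.

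The opens $\Spec A[1/f]$, for $f\in J\cap\varpi A^\circ$, cover $\sU$ and are stable under intersection. For such an $f$, cor.~\ref{transfer} applied to the ideal $(f)$ gives
\[
\sO^\circ(X[1/f])[1/f]=A^\circ[1/f]=A[1/f].
\]
By lemma~\ref{alg}, analytification is fully faithful over each of these opens, and the restriction of $V$ to $X[1/f]$ lies in its essential image. We conclude by gluing.
\end{proof}

\subsection{Proof of theorems \ref{T1} and \ref{T2}.}\hfill

\smallskip\noindent\emph{Point $(1)$ of th.~\ref{T2}.} Fix $h\in\m^\flat$, $\eps>0$ and $k\geq1$. Let $V_m\subset V$ be the affinoid $\{|\varpi|^m\le|h|\}$. Choose $n$ with $n\eps\geq k$, so that $|h|^\eps\le|\varpi|^k$ outside $V_n$.

Take $m\geq n$. For $b\in\sO^\circ(V_m)$, let $\tilde b$ be given by prop.~\ref{runge} on the tube $V[1/h]$, and let $\hat b\in S$ be the extension of $h^{2\eps}\tilde b$ by zero. Then $|\hat b|\le|h|^\eps$. Since $\sup_X|h|<1$, we can choose $m$, independently of $b$, so large that
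\[
|\hat b-h^{2\eps}b|\le|\varpi|^k\quad\text{on }V_n.
\]
By lemma~\ref{frames}, we can write $h^\eps e=\sum b_i\otimes b_i'$ with $b_i,b_i'\in\sO^\circ(V_m)$. It follows that
\begin{equation}\label{modk}
\Big|h^{5\eps}e-\sum\hat b_i\otimes\hat b_i'\Big|\le|\varpi|^k\quad\text{on all of }V\times_UV .
\end{equation}
By \S\ref{almost} and cor.~\ref{transfer}, $S/\varpi^k$ is almost finite \'etale over $A^\circ/\varpi^k$.

By (P4), some $b\in\sO^\circ(V_m)$ has trace $h^\eps$. Then $\Tr\hat b\equiv h^{3\eps}$ modulo $\varpi R$. As $\eps$ is arbitrary, we get
\[
h^{1/p^j}R\subset\Tr(S)+\varpi h^{1/p^{j+1}}R\qquad(j\geq0).
\]
Hence $h^\sharp=\Tr(\sum_j\varpi^jz_j)$ for suitable $z_j\in S$, and the trace is almost surjective.

Finally, Frobenius is an isomorphism of sheaves $\sO^\circ/\varpi^{1/p}\to\sO^\circ/\varpi$ on $V$. So any $z\in S$ has a $p$-th root in $H^0(V,\sO^\circ/\varpi^{1/p})$. The obstruction to lifting this root to $S$ lies in $H^1(V,\sO^\circ)$, which is killed by $h^{1/p}$ (lemma~\ref{zero}). Thus $h^\sharp z$ is a $p$-th power in $S/\varpi$, and Frobenius is almost surjective.

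\smallskip\noindent\emph{Theorem~\ref{T1}.} Point $(2)$ has just been proved. Points $(1)$ and $(3)$ follow from cor.~\ref{finw} and prop.~\ref{main}.

\smallskip\noindent\emph{Point $(2)$ of th.~\ref{T2}.} By cor.~\ref{finw} and prop.~\ref{main}, $(d)$ implies $(a)$ and $(c)$. Clearly $(a)$ implies $(b)$. It remains to show that each of $(b)$ and $(c)$ implies that $\pi_*\sO_V$ is generated by finitely many global sections, since this gives $(d)$.

Under $(c)$, this holds because $\sU$ is a quasi-compact open of an affine scheme. Under $(b)$, note first that $S$ spans the fibre of $\pi_*\sO_V$ at any $x\in U$: use \eqref{modk} with $h(x)\neq0$ and $|\varpi|^k<|h(x)|^{5\eps}$. Now choose finitely many generators $f_i\in\m$ of $J$. A finitely generated submodule of $S$ that contains all the $f_iS$ spans every fibre.

\smallskip\noindent\emph{Point $(3)$ of th.~\ref{T2}.} The case of a $p$-group follows from cor.~\ref{finw} and prop.~\ref{main}. The other groups are treated in the next paragraph. \qed

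\subsection{A prophylactic example.}
Let $\ell\ne p$ be a prime dividing $|G|$. A $G$-torsor induced from a $\Z/\ell$-torsor is a disjoint union of copies of it. So it suffices to construct a $\Z/\ell$-torsor that violates $(d)$.

Take a perfectoid field $K$, of either characteristic, such that $K^\flat$ contains $\mu_\ell$ and elements $u_0,u_1,\dots$ whose absolute values are distinct modulo $|K^\times|^\ell$. For instance, start from $\mathbf C_p$ or its tilt, adjoin countably many variables with their $p$-power roots, and complete for a Gauss norm whose radii are multiplicatively independent modulo $p^{\mathbf Q}$.

For $n\geq1$, put $F=\sum_{i=0}^nu_ix_i^\ell$. Let $C_n$ be the completed perfection of the algebra of the classical $K^\flat$-affinoid
\[
Y_n=\{x\in\mathbf A^{n+1}:\ F(x)=1,\ \ |u_ix_i^\ell|\le1\text{ for all }i\}.
\]
The group $\mu_\ell$ acts freely by scalars, so $C_n$ is a Galois extension of the perfectoid algebra $D_n=C_n^{\mu_\ell}$.

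\begin{lemma}\label{BU}
The $D_n$-module $C_n$ cannot be generated by $n$ elements.
\end{lemma}

\begin{proof}
Otherwise its direct summand of weight one is generated by elements $s_1,\dots,s_n$. This summand contains $x_0,\dots,x_n$, so the $s_i$ have no common zero. This property survives small perturbations. We may thus assume $s_i=P_i^{1/q}$, where $q\equiv1\pmod\ell$ is a power of $p$, and $P_i$ is a polynomial whose monomials have degrees $\equiv1\pmod\ell$. Using $F=1$, we make the $P_i$ homogeneous of a common degree $a\equiv1\pmod\ell$.

Their common zero locus in $\mathbf P^n$ supports a zero-cycle of degree $a^n$, namely the localized top Chern class of $\sO(a)^n$ \cite[prop.~14.1]{F}. So it has a point $x$ over an extension $K'/K^\flat$ of degree prime to $\ell$. The ramification index of $K'$ is prime to $\ell$, so the $|u_i|$ remain distinct modulo $|K'^\times|^\ell$. The non-zero terms of $F(x)$ therefore have distinct absolute values, and $|F(x)|=\max|u_ix_i^\ell|\neq0$. Then $x/F(x)^{1/\ell}$ is a point of $Y_n$ at which all the $s_i$ vanish, a contradiction.
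\end{proof}

Let $V_n\to W_n=\Spa(A_n,A_n^\circ)$ be the untilt over $K$ of this torsor. Let $A$ be the algebra of sequences $(a_n)\in\prod A_n$ such that $|a_n-\lambda|\to0$ for some $\lambda\in K$, with the supremum of the spectral norms. It is uniform. The ring $A^\circ/\varpi$ consists of the sequences that are eventually equal to a constant in $K^\circ/\varpi$, so $A$ is perfectoid.

The element $g=(\varpi^n)_n$ is a non-zero-divisor with compatible $p$-power roots. In $X=\Spa(A,A^\circ)$ we have $X[1/g]=\coprod W_n$. By lemmas \ref{tilt} and \ref{BU}, the torsor $V=\coprod V_n$ violates $(d)$. This finishes the proof of th.~\ref{T2}.

\begin{rem}
For this $V$, the algebra $S$ is $\varpi$-adically complete and almost finite \'etale modulo every $\varpi^k$, but it is not almost finitely generated. The difficulty pointed out in \cite[\S5.2]{A}, of lifting along an ideal that is not tight, is thus a real obstruction.
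\end{rem}

\subsection{Infinite monodromy.}
Let $\LL$ be a $\Z_p$-local system of rank $r$ on $U$. By pro-\'etale descent \cite[lem.~17.1.8]{SW}, $\sE=\LL\otimes_{\Z_p}\widehat\sO$ is a vector bundle on $U$. We norm its fibres by declaring the bases of $\LL$ orthonormal. Let $\sE^\circ(U)$ be the module of sections of norm $\le1$.

\begin{thm}\label{Tloc}
Assume that $U$ has finite dimension, or that $J$ is finitely generated and $\LL/p$ comes from $\sU$. Then $\sE^\circ(U)$ is almost finite projective over $A^\circ$. More precisely, there is $N$ such that multiplication by any $f\in\m$ factors through $(A^\circ)^{4N}$. In dimension $d$ one can take $N=(d+1)r$.
\end{thm}

\begin{proof}
Let $W\subset U$ be affinoid. Let $Y_n\to W$ be the torsor of bases of $\LL/p^n$, and let $C^\circ$ be the completed union of the $\sO^\circ(Y_n)$. Put $G=\mathrm{GL}_r(\Z_p)$. Then $\sE^\circ(W)=M^G$, where $M=(C^\circ)^r$ carries the diagonal action.

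$a)$ \emph{For every $\eps>0$, $\varpi^\eps$ kills the cokernel of $M^G\to(M/\varpi)^G$.} The $G$-modules $M/\varpi^k$ are discrete. A class in $H^1(G,M/\varpi)$ comes from the cohomology of some $\mathrm{GL}_r(\Z/p^n)$ with values in a semilinear $\sO^\circ(Y_n)$-module. It is therefore killed by the traces of elements of $\sO^\circ(Y_n)$, hence by $K^{\circ\circ}$ by (P4). So $K^{\circ\circ}$ kills the cokernel of each map $(M/\varpi^{k+1})^G\to(M/\varpi^k)^G$. We lift successively, with losses $\varpi^{\eps_k}$ such that $\sum\eps_k\le\eps$. The same argument applies to the dual local system.

$b)$ The module $P=(\sO^\flat(Y_1)^r)^{\mathrm{GL}_r(\F_p)}$ is projective of rank $r$ over $\sO^\flat(W)$, and it is a quotient of $\sO^\flat(Y_1)^r$ by the trace. It is generated by $N$ elements, with $N$ independent of $W$. In finite dimension this is prop.~\ref{forster}. In the other case it follows from the implication $(c)\Rightarrow(d)$ of th.~\ref{T2} and from lemma~\ref{tilt}.

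We thus have equivariant matrices $\alpha$ and $\beta$ over $\sO^\flat(Y_1)$, of sizes $N\times r$ and $r\times N$, with $\beta\alpha=1$. The representation is defined over $\F_p$, so taking $p$-th roots of the entries preserves these properties. Given $0<\eps<1/4$, we may therefore assume that the entries are bounded by $|\varpi|^{-\eps}$.

Identify $\sO^{\flat\circ}(Y_1)/\varpi$ with $\sO^\circ(Y_1)/\varpi$. By $a)$, the reductions of $\varpi^{2\eps}\alpha$ and $\varpi^{2\eps}\beta$ lift to equivariant matrices $\alpha',\beta'$ over $C^\circ$. They satisfy $\beta'\alpha'\equiv\varpi^{4\eps}$ modulo $\varpi$. Divide each by $\varpi^{2\eps}$ and correct by an isometry, as in lemma~\ref{frames}. The result is a $2\eps$-frame on $W$. So $\sE$ has width $\le N$.

$c)$ Let $h\in\m^\flat$. By th.~\ref{oka}, $\sE$ has an $\eps$-frame $(\alpha,\beta)$ of size $2N$ on the tube $X[1/h]$. By extension by zero, $h^{2\eps}\alpha$ defines a map $\sE^\circ(U)\to(A^\circ)^{2N}$. The columns of $h^{2\eps}\beta$ extend by zero to elements of $\sE^\circ(U)$: on each affinoid open of $U$, embed $\sE$ in $\sO^N$ by a frame and apply lemma~\ref{zero}. The composite of the two maps is multiplication by $h^{4\eps}$. We conclude by prop.~\ref{two}.
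\end{proof}

\section*{Index of symbols.}
\noindent $X,\ U,\ \sU,\ \m,\ R,\ S$ \dotfill \ref{setup}\par
\noindent $e$ \dotfill \ref{almost}\par
\noindent $(U,t),\ U_n,\ \m^\flat$ \dotfill \S\ref{approx}\par
\noindent $\eps$-frame, width \dotfill \S\ref{glue}

\end{document}
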